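# Exact Travelling Solitons in Non-Integrable Lattices: Case Study of the Discrete Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic discrete nonlinear Schrödinger equation has exact, exponentially localized travelling solitons of arbitrarily small mass for every velocity $0.4345<|c|<2$, where $2$ is the maximal group velocity. These are relative periodic solutions whose profiles solve an $S^1$-equivariant functional differential equation and are in resonance with a linear wave. We treat the frequency as an unknown and detect the solutions by a winding number, so that no lower bound on the exponentially small radiation is needed. The same argument gives solitary waves without ripples in the diatomic Fermi–Pasta–Ulam–Tsingou chain for every mass ratio. It also gives radiationless subsonic kinks in the discrete sine-Gordon equation for a sequence of coupling constants.

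## 1. Introduction

A lattice has no continuous translation symmetry, so a wave travelling through it is a *relative periodic solution*: after a fixed time it reappears shifted, and possibly rotated in phase. Its profile solves a functional differential equation (FDE) with advanced and retarded arguments. Often the wave is in resonance with a linear wave of the lattice. A localized pulse then tends to radiate and slow down, and it is unclear whether any localized wave can travel forever.

The standard example is the discrete nonlinear Schrödinger equation (DNLS)
$$i\dot\psi_n+\psi_{n+1}+\psi_{n-1}+|\psi_n|^2\psi_n=0,\qquad n\in\mathbb Z .$$
Whether it has localized solutions $e^{i\omega t}\phi(n-ct)$ with $c\neq0$ has been discussed since the early 1990s (see, for example, [9, 1, 20]). Formal asymptotics and numerics indicate that a single moving hump always carries an oscillating tail [20]. Pelinovsky and Rothos [21] reduced the problem near $|c|=2$ to a third-order Schrödinger equation. They predicted double-humped solitons on the basis of formal and numerical results for that equation (cf. [8]). Bernier and Faou [6] constructed approximate travelling waves that persist for long finite times. To our knowledge, no exact travelling soliton has been shown to exist, at any velocity.

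Two other classical lattices are in a similar situation. For the diatomic Fermi–Pasta–Ulam–Tsingou (FPUT) chain, the known pulses have small periodic ripples at infinity [10, 11], while truly localized waves have been predicted at isolated mass ratios [23]. For the discrete sine-Gordon (Frenkel–Kontorova) equation, radiationless $4\pi$-kinks were observed numerically by Peyrard and Kruskal [22]. The existence theorems concern supersonic waves [16] or other on-site potentials [7].

In all three problems one looks for an orbit connecting saddle-center equilibria. Lombardi [17] showed that, for small amplitudes, the obstruction to a single hump is exponentially small and generically non-zero. Jézéquel, Bernard and Lombardi [15] found multi-loop orbits homoclinic to the nearby periodic orbits, but not to the equilibrium. The mechanism by which a second hump absorbs the radiation of the first is due to Mielke, Holmes and O'Reilly [19], who start from a given homoclinic orbit. In the exponentially small regime, the rigorous results that we know of [3, 4] concern ordinary differential equations. They rest on an asymptotic formula for the splitting with a non-zero Stokes constant.

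We avoid such formulas by a scheme resembling the one used by Balanov, Kravetc, Krawcewicz and Rachinskii [2] for the Hopf bifurcation of relative periodic solutions of FDEs. The drift along the group orbit is made an unknown, a constraint removes the degeneracy caused by the group, and a topological count of crossings replaces genericity assumptions. In our setting the twisted degree of [2] is replaced by a winding number.

The new observation is that the constraint makes the radiation amplitude purely imaginary. Its *phase* is then known although its *size* is not. Either the amplitude vanishes and there is a soliton with one hump, or a certain phase winds infinitely often and produces solitons with two humps. We do not decide which case occurs, and we do not address stability.

Section 2 fixes the terminology. Section 3 contains the general existence result (Theorem 3.1) and its proof. Section 4 treats the DNLS, the diatomic chain and the sine-Gordon lattice (Theorems 4.1–4.3). An elementary inequality is proved in the Appendix.

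## 2. Reversible-Equivariant Terminology

We consider two settings at once. In the *complex case*, $V=\mathbb C^d$ and $S^1$ acts on $V$ by multiplication. In the *real case*, $V=\mathbb R^d$. A star denotes the conjugate transpose, and gradients refer to the inner product $\operatorname{Re}u_1^*u_2$. For $z\in\mathbb C^d$, put $[z]:=z$ in the complex case and $[z]:=z+\bar z$ in the real case.

Fix a real orthogonal matrix $S$ with $S^2=\mathrm{Id}$. The *reflection* of a function $u:\mathbb R\to V$ is $x\mapsto S\,\overline{u(-x)}$.

A *quasi-polynomial* $P(k)$ is a $d\times d$ matrix polynomial in $k$, $e^{ik}$ and $e^{-ik}$. Thus $P(-i\partial_x)$ is a combination of derivatives and integer shifts. The Fourier transform is $\hat u(k)=\int e^{-ikx}u(x)\,dx$. The letter $C$ denotes constants independent of the small parameter $\varepsilon$.

## 3. Reversible Systems of FDEs with One Resonance

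### 3.1. Setting and assumptions

Consider the equation
$$P_\varepsilon(-i\partial_x)u=\varepsilon^2\,Q_\varepsilon(-i\partial_x)N_\varepsilon(u),\qquad u:\mathbb R\to V. \tag{3.1}$$
Here $P_\varepsilon,Q_\varepsilon$ are quasi-polynomials of bounded degree whose coefficients are continuous in $\varepsilon\in[0,\varepsilon_o]$. Solutions are continuous functions satisfying (3.1) in the sense of distributions. In the applications they are automatically classical. Put $M_\varepsilon:=P_\varepsilon^{-1}Q_\varepsilon$. We usually omit the index $\varepsilon$.

The first two assumptions say that (3.1) is variational and symmetric.

**(A0)** $N_\varepsilon=\nabla W_\varepsilon$, where $W_\varepsilon:V\to\mathbb R$ and its $u$-derivatives up to order three are continuous in $(\varepsilon,u)$, and $W_\varepsilon(u)=O(|u|^3)$ at $0$. The function $W_\varepsilon$ is invariant under $u\mapsto S\bar u$ and, in the complex case, under $S^1$.

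**(A1)** For real $k$, one has $M(k)=M(k)^*=S\overline{M(k)}S$. In the real case, also $M(-k)=\overline{M(k)}$.

The next two say that there is exactly one resonant linear wave.

**(A2)** The only real zeros of $\det P_0$ are $0$, a number $\nu_o>0$ and, in the real case, $-\nu_o$. For large $|k|$ in some strip around $\mathbb R$, the matrix $P_\varepsilon(k)$ is invertible and $|M_\varepsilon(k)|\le C/|k|$, uniformly in $\varepsilon$.

**(A3)** For $\varepsilon>0$, the functions
$$M(k)-\frac{v(k)v(\bar k)^*}{k^2+\varepsilon^2}\qquad\text{and}\qquad M(k)-\frac{\chi\,ww^*}{k-\nu}$$
are holomorphic in fixed discs around $0$ and $\nu_o$, respectively. Here:

- $\chi=\pm1$ is fixed;
- $\nu\in\mathbb R$, $w\in\mathbb C^d\setminus\{0\}$ and the holomorphic $\mathbb C^d$-valued function $v$ depend continuously on $\varepsilon\in[0,\varepsilon_o]$;
- at $\varepsilon=0$, one has $\nu=\nu_o$ and $v_o:=v(0)\ne0$;
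- $S\bar w=w$ and $S\overline{v(k)}=v(k)$ for real $k$, and in the real case $v(-k)=\overline{v(k)}$.

Finally, the long-wave limit has a pulse.

**(A4)** The real scalar equation
$$\ddot a=a-v_o^*N_0(av_o) \tag{3.2}$$
has a positive even solution $a(\tau)$ that tends to $0$ as $\tau\to\infty$.

### 3.2. Existence of localized solutions

**Theorem 3.1.** *Assume (A0)–(A4). In the real case, assume also $\chi=1$. Then (3.1) has non-zero exponentially decaying solutions for a sequence of values $\varepsilon\to0$. More precisely, at least one of the following holds.*

*(i) (One hump.) For all small $\varepsilon>0$ there is a solution with $u(-x)=S\overline{u(x)}$. In this case put $L=\infty$.*

*(ii) (Two humps.) For a sequence $\varepsilon\to0$ there is a solution with $u(2L-x)=gS\overline{u(x)}$, where $|g|=1$ and $\varepsilon L\to\infty$.*

*In both cases,*
$$|u(x)|\le Ce^{-\varepsilon|x|}\ \text{ for }x<L,\qquad \sup_{x<L}|u(x)-a(\varepsilon x)v_o|\to0\ \text{ as }\varepsilon\to0. \tag{3.3}$$

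### 3.3. Proof of Theorem 3.1

The proof has six steps. Throughout, $\varepsilon>0$ is small, $\tau:=\varepsilon x$ and $\Omega:=\nu/\varepsilon$. A dot denotes $d/d\tau$ and a prime denotes $d/dx$.

*(a) Splitting off the critical modes.* Put $v_\pm:=v(\pm i\varepsilon)$. By (A3), $v_\pm\in V$, $S\bar v_+=v_-$ and $v_+-v_-=O(\varepsilon)$. Define $\hat G$ by
$$M(k)=\frac1{2i\varepsilon}\Big(\frac{v_+v_-^*}{k-i\varepsilon}-\frac{v_-v_+^*}{k+i\varepsilon}\Big)+\frac{\chi ww^*}{k-\nu}-\frac{\chi\bar w\bar w^*}{k+\nu}+\hat G(k), \tag{3.4}$$
where the term with $k+\nu$ is present only in the real case.

Fix a small $\eta>0$ such that $\det P_0$ has no non-real zeros in the strip $|\operatorname{Im}k|\le2\eta$. Then $\hat G$ is holomorphic in this strip and $|\hat G(k)|\le C/(1+|k|)$ there. Outside the discs of radius $\eta$ around the real zeros of $\det P_0$, this bound follows from (A2) and $v_+-v_-=O(\varepsilon)$. Inside them it follows from the maximum principle.

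By the Paley–Wiener theorem, $e^{2\eta|x|}G$ is bounded in $L^2$, so
$$\int e^{\eta|x|}|G(x)|\,dx\le C .$$
By dominated convergence, $G$ is continuous in $\varepsilon>0$ in this norm. The pole terms in (3.4) have the symmetries listed in (A1). Hence $G(-x)=G(x)^*=S\overline{G(x)}S$, and $G$ is real in the real case.

Let $X=(A,B,Z)$, where $Z\in\mathbb C$ and $A,B$ are complex or real according to the case. Consider the system
$$\dot A=-A+\tfrac12v_-^*f,\qquad \dot B=B-\tfrac12v_+^*f,\qquad \dot Z=i\Omega Z+i\chi w^*f, \tag{3.5}$$
$$u=Av_++Bv_-+\varepsilon[Zw]+\varepsilon^2\,G*f, \tag{3.6}$$
with convolution in $x$. If $f:\mathbb R\to V$ is continuous and $O(e^{\eta|x|})$, then (3.5)–(3.6) imply
$$P(-i\partial_x)u=\varepsilon^2Q(-i\partial_x)f .$$
To see this, suppose first that $f$ has compact support and $X$ vanishes near $-\infty$. Then (3.4) gives $\hat u=\varepsilon^2M\hat f$ on the line $\operatorname{Im}k=-\eta$. Solutions with $f=0$ may be added, because $PM=Q$ is entire and so $P(\pm i\varepsilon)v_\pm=P(\nu)w=0$ (and $P(-\nu)\bar w=0$ in the real case). The general case follows by truncating $f$ and passing to the limit.

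It therefore suffices to solve (3.5)–(3.6) with $f=N(u)$.

*(b) Reduction.* This step is a Lipschitz version of the center manifold reduction of [14, 12]. Multiply $W$ by a smooth radial cut-off that equals $1$ for $|u|\le|v_o|\max a+1$. This preserves (A0) and (A4) and does not affect solutions satisfying (3.3). It also gives
$$|N(u_1)-N(u_2)|\le C\min\{1,|u_1|+|u_2|\}\,|u_1-u_2|. \tag{3.7}$$

Consider the space of continuous functions $u$ with $e^{-\eta|x|}u(x)\to0$ at infinity, with the weighted supremum norm. Given $X(0)$ and $u$, solve (3.5) with $f=N(u)$ and insert the result into the right-hand side of (3.6). In the variable $x$, the forcing terms in (3.5) carry a factor $\varepsilon$, and the homogeneous solutions grow at most like $e^{\varepsilon|x|}$. So the resulting map of $u$ has Lipschitz constant $O(\varepsilon)$.

Let $U(X(0))$ be the value at $x=0$ of its unique fixed point. Then $U$ is continuous in $\varepsilon>0$, and
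$$|U(X_1)-U(X_2)|\le C\big(|A_1-A_2|+|B_1-B_2|+\varepsilon|Z_1-Z_2|\big), \tag{3.8}$$
$$U(X)=Av_++Bv_-+O(\varepsilon|X|). \tag{3.9}$$
By uniqueness and translation invariance, the fixed point satisfies $u=U(X)$ for all $x$. Consequently, the solutions of the ordinary differential equation (3.5) with $f=N(U(X))$ give solutions $u=U(X)$ of (3.5)–(3.6). We call this equation the *reduced system*.

Uniqueness also transfers the symmetries. Put
$$R(A,B,Z):=(\bar B,\bar A,\bar Z).$$
If $X(\tau)$ solves the reduced system, so does $RX(-\tau)$, and it corresponds to the reflection of $u$. In the complex case, $gX$ is a solution for every $g\in S^1$.

The term $i\Omega Z$ does not change $|Z|$, so Gronwall estimates for the reduced system are uniform in $\varepsilon$. In particular, by (3.7) and (3.8),
$$|X(\tau_1)|\le e^{C|\tau_1-\tau_2|}|X(\tau_2)|,\qquad |u|+|\dot u|\le C|X|,\qquad |f|+|\dot f|\le C|X|^2, \tag{3.10}$$
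where the derivatives exist almost everywhere.

*(c) Conservation laws.* We derive two Noether identities (cf. [5]). For functions $f_1,f_2$, put
$$J[f_1,f_2](x):=\iint_{y<x<z}\big(f_1(y)^*G(y-z)f_2(z)-f_1(z)^*G(z-y)f_2(y)\big)\,dy\,dz .$$
Since $G(-x)=G(x)^*$,
$$J[f_1,f_2]'=f_1^*(G*f_2)-(G*f_1)^*f_2. \tag{3.11}$$
From (3.5),
$$2\frac{d}{d\tau}(\bar AB)=f^*Bv_--\overline{f^*Av_+},\qquad \frac d{d\tau}|Z|^2=2\chi\operatorname{Im}(f^*Zw). \tag{3.12}$$
Differentiating (3.6) gives
$$\dot u=Bv_--Av_++[i\nu Zw]+Kf+\varepsilon^2G*\dot f$$
with a skew-Hermitian matrix $K$. Put $\gamma:=\chi\nu/4$ in the complex case and $\gamma:=\chi\nu/2$ in the real case. Since $\operatorname{Re}f^*\dot u=\frac d{d\tau}W(u)$, formulas (3.11) and (3.12) show that
$$H:=2\operatorname{Re}(\bar AB)-2\gamma|Z|^2-W(u)+\frac{\varepsilon^2}2\operatorname{Re}\big(f^*(G*f)-J[f',f]\big)$$
is constant along solutions. In the complex case, $S^1$-invariance gives $\operatorname{Im}f^*u=0$, so that
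$$I:=2\operatorname{Im}(\bar AB)+\frac{\varepsilon\chi}2|Z|^2+\frac{\varepsilon^3}2\operatorname{Im}J[f,f]$$
is constant as well. In the real case put $I:=0$.

By (3.10) and the decay of $G$, all the non-local terms converge and are bounded by $C|X(\tau)|^4$. Hence $H=I=0$ on every solution that tends to $0$ as $\tau\to-\infty$. Moreover, on any solution with $H=I=0$,
$$\big|\bar AB-\gamma|Z|^2\big|\le C(\varepsilon+|X|)\,|X|^2\qquad\text{whenever }|X|\le1. \tag{3.13}$$

*(d) The decaying solution and the constraint.* Put $A_o:=(a-\dot a)/2$ and $B_o:=(a+\dot a)/2$. These functions solve the first two equations of (3.5) with $v_\pm=v_o$ and $f=N_0((A+B)v_o)$. As $\tau\to\infty$, the function $e^\tau A_o$ has a positive limit and $B_o=O(e^{-2\tau})$.

For a large fixed $T_o$, consider on $[T_o,\infty)$ the equations
$$A=e^{T_o-\tau}A_o(T_o)+\tfrac12\int_{T_o}^\tau e^{s-\tau}v_-^*f\,ds,$$
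$$B=\tfrac12\int_\tau^\infty e^{\tau-s}v_+^*f\,ds,\qquad Z=-i\chi\int_\tau^\infty e^{i\Omega(\tau-s)}w^*f\,ds,$$
where $f=N(U(X))$. By (3.7) and (3.8), they define a contraction on the ball $\sup e^{\tau-T_o}|X|\le2A_o(T_o)$, uniformly in $\varepsilon$. We obtain a solution $X^s$ of the reduced system, continuous in $\varepsilon>0$, with
$$|X^s|\le Ce^{-\tau},\qquad |B^s|+|Z^s|\le Ce^{-2\tau}\qquad(\tau\ge-1). \tag{3.14}$$

The limit problem has only the solution $(A_o,B_o)$ in the same ball. So (3.9) and the Arzelà–Ascoli theorem give $(A^s,B^s)\to(A_o,B_o)$ in $C^1[-1,\infty)$ as $\varepsilon\to0$. The corresponding $f^s$ converges in $L^1(d\tau)$ on this half-line. By the Riemann–Lebesgue lemma, $Z^s\to0$ uniformly there.

We now use up the freedom of shifts and rotations by imposing the constraint
$$A^s(0)=\overline{B^s(0)}. \tag{3.15}$$
The function $|A^s|^2-|B^s|^2$ converges in $C^1$ to $-a\dot a$. The limit has a simple zero at $0$, because $a$ is not constant and hence $\ddot a(0)\neq0$. So a unique small shift gives $|A^s(0)|=|B^s(0)|$. Both numbers are close to $a(0)/2>0$. Thus (3.15) already holds in the real case, and it holds after a unique small rotation in the complex case.

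The shift and the rotation are continuous in $\varepsilon$ and tend to zero, so the properties above persist on $[0,\infty)$.

The solution $X(\tau):=RX^s(-\tau)$ tends to $0$ as $\tau\to-\infty$. By (3.15),
$$X(0)=X^s(0)+(0,0,\sigma), \tag{3.16}$$
where $\sigma=\sigma(\varepsilon):=-2i\operatorname{Im}Z^s(0)$ is continuous, *purely imaginary*, and tends to $0$ with $\varepsilon$.

*(e) Passage near the equilibrium.* The errors in the next statement are relative, so it applies however small $\sigma$ is.

**Proposition 3.2.** *Let $X$ be a solution of the reduced system with $H=I=0$ that satisfies (3.16) for some $\sigma\in\mathbb C\setminus\{0\}$. If $\varepsilon$ and $|\sigma|$ are small, there is a time $\tau_*>0$, continuous in $(\varepsilon,\sigma)$, such that:*

*(i) $|A(\tau_*)|=|B(\tau_*)|\ne0$ and $e^{-\tau_*}\le C|\sigma|$;*

*(ii) $|X|\le Ce^{-\tau}$ and $|X-X^s|\le C|\sigma|$ on $[0,\tau_*]$;*

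*(iii) at $\tau=\tau_*$, one has $\chi\operatorname{Re}(\bar AB)>0$ and*
$$\frac{\gamma Z^2}{AB}=\frac{\sigma^2}{|\sigma|^2}\,e^{2i\Omega\tau_*}(1+\rho),\qquad|\rho|<\tfrac12. \tag{3.17}$$

*Proof.* Take a large $T$, to be fixed at the end, and put $\theta:=e^{-T}$. The constants $C$ and those in $O(\cdot)$ do not depend on $T$ until then. The numbers $\varepsilon$ and $|\sigma|$ are taken small depending on $T$. Write $Y:=X-X^s=(Y_A,Y_B,Y_Z)$.

On $[0,T]$, Gronwall's inequality gives $|Y|\le C_T|\sigma|$. By (3.8),
$$|f-f^s|\le C(|Y_A|+|Y_B|)+C_T\varepsilon|\sigma|.$$
Since $Y_A(0)=Y_B(0)=0$, a second application gives $|Y_A|+|Y_B|+|f-f^s|\le C_T\varepsilon|\sigma|$. Hence
$$|Y_A(T)|\le\theta|\sigma|,\qquad |e^{-i\Omega T}Y_Z(T)-\sigma|\le\theta|\sigma|. \tag{3.18}$$
Also, $A(T)=A_o(T)(1+O(\theta))$ and $|B(T)|+|Z(T)|\le C\theta^2$, where $A_o(T)$ is positive and comparable to $\theta$.

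Let $\tau_*\in(T,\infty]$ be the first time after $T$ at which $|B|=|A|$. By (3.13), there is a small $\delta>0$ such that $|B|\le|A|$ and $|X|\le\delta$ imply $|X|\le C|A|$. In that region $\dot A=-A+O(|A|^2)$, so $|A|$ decreases exponentially and $|X|\le C\theta<\delta$. Thus $X$ stays in the region up to time $\tau_*$, and
$$A(\tau)=A_o(T)e^{T-\tau}(1+O(\theta)),\qquad |X|\le C|A|\le Ce^{-\tau}\qquad(T\le\tau<\tau_*). \tag{3.19}$$

On this interval, (3.7) gives $|f-f^s|\le Ce^{-\tau}|Y|$. Put $m:=\sup_{[T,\tau_*)}|Y|$. Integrate the equations for $Y_A$ and $Y_Z$ forward from $T$, and the equation for $Y_B$ backward from $\tau_*$. With (3.18) this yields
$$|Y_A|+|e^{-i\Omega\tau}Y_Z-\sigma|\le C\theta(|\sigma|+m),\qquad |Y_B|\le|Y_B(\tau_*)|+C\theta m, \tag{3.20}$$
where $Y_B(\infty)=0$.

If $\tau_*=\infty$, then (3.20) gives $m\le C|\sigma|$ and therefore $|Y_Z|\ge|\sigma|/2$ for all $\tau\ge T$. This is impossible, since $X$ and $X^s$ both tend to $0$. So $\tau_*$ is finite.

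Put $r:=|A(\tau_*)|$. By (3.19), $r$ is comparable to $e^{-\tau_*}$. At $\tau_*$,
$$\frac d{d\tau}\big(|B|^2-|A|^2\big)=4r^2+O(r^3)>0,$$
so $\tau_*$ depends continuously on the data. By (3.13),
$$\gamma|Z|^2=\bar AB\,(1+O(\theta))\qquad\text{at }\tau_*. \tag{3.21}$$
Together with (3.14), this gives $r\le C|Z(\tau_*)|\le C|Y_Z(\tau_*)|+Cr^2$ and $|Y_B(\tau_*)|\le r+Cr^2$. Hence
$$|Y_B(\tau_*)|\le2r\le C|Y_Z(\tau_*)|\le C(|\sigma|+\theta m).$$
Inserting this into (3.20), we get $m\le C|\sigma|$ and $r\le C|\sigma|$. This proves (i) and (ii).

Finally, (3.20) and $|Z^s(\tau_*)|\le C|\sigma|^2$ give
$$Z(\tau_*)=\sigma e^{i\Omega\tau_*}(1+O(\theta)).$$
By (3.19), $A/\bar A=1+O(\theta)$. So (3.21) implies (iii), once $T$ is fixed large enough. $\square$

*(f) Counting crossings.* Return to the solution $X$ of Step (d). If $\sigma(\varepsilon)=0$, then $X=X^s$ is invariant under reflection, and $u=U(X)$ satisfies (3.3) with $L=\infty$. If this happens for all small $\varepsilon$, we are in case (i).

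Otherwise, for every small $\varepsilon_1$, the open set $\{\varepsilon\in(0,\varepsilon_1):\sigma(\varepsilon)\ne0\}$ has a component $(\varepsilon_-,\varepsilon_+)$. On it, Proposition 3.2 defines a continuous curve
$$\Psi(\varepsilon):=\frac{Z^2}{AB}(\tau_*)\in\mathbb C\setminus\{0\}.$$
Since $\sigma$ is purely imaginary, $\sigma^2/|\sigma|^2=-1$. By (3.17), a continuous argument $\Theta$ of $\Psi$ differs from $2\Omega\tau_*$ by a bounded function.

As $\varepsilon\downarrow\varepsilon_-$ we have $\sigma\to0$, whether or not $\varepsilon_-=0$. So $\tau_*\to\infty$ and $\Theta\to\infty$. The curve $\Psi$ therefore crosses the positive real axis infinitely many times.

Take $\varepsilon$ with $\Psi(\varepsilon)>0$, and put $g:=AB/|AB|$, evaluated at $\tau_*$. At that time $A=g\bar B$, $B=g\bar A$ and $Z=g\bar Z$. In other words,
$$X(\tau_*)=gRX(\tau_*).$$
In the real case, Proposition 3.2(iii) gives $g=\chi=1$. So in both cases $gRX(2\tau_*-\tau)$ solves the reduced system, and by uniqueness it equals $X(\tau)$.

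Thus $u=U(X)$ has the symmetry required in (ii), with $L=\tau_*/\varepsilon$. Estimates (3.3) follow from (3.9), Step (d) and Proposition 3.2(ii). They show that the cut-off is inactive. Since $\varepsilon_1$ is arbitrary and $e^{-\varepsilon L}\le C|\sigma|$, case (ii) holds. $\square$

**Remark 3.3.** The crossings need not be transversal, but they persist, as in [2]. Suppose the data depend continuously on a further real parameter $\alpha$, and the assumptions hold uniformly. Then $\sigma$ and $\Theta$ are continuous in $(\alpha,\varepsilon)$. A change of sign of $\Theta-2\pi l$ at $\alpha=\alpha_o$, with $l\in\mathbb Z$, is a non-zero degree. By the continuation property of the degree, it gives a connected branch of two-hump solutions over a neighborhood of $\alpha_o$.

## 4. Travelling Waves in Lattices

Let $y_*=4.4934\ldots$ be the root of $\tan y=y$ in $(\pi,3\pi/2)$, and put
$$c_*:=|\cos y_*|=\max_{y\ge\pi}\frac{|\sin y|}{y}=0.21723\ldots$$

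### 4.1. The discrete nonlinear Schrödinger equation

Consider
$$i\frac{d\psi_n}{dt}+\psi_{n+1}+\psi_{n-1}+|\psi_n|^{2p}F(|\psi_n|^2)\psi_n=0, \tag{4.1}$$
where $p\ge1$ and $F$ is a smooth real function on $[0,\infty)$ with $F(0)\ne0$. This includes the focusing and defocusing cubic equations ($p=1$, $F=\pm1$). It also includes the saturable equation, for which travelling solitons were found numerically in [18].

**Theorem 4.1.** *For every $c$ with $2c_*<|c|<2$, equation (4.1) has infinitely many solutions*
$$\psi_n(t)=e^{i\omega_jt}\phi_j(n-ct),\qquad j=1,2,\dots,$$
*with $\omega_j\in\mathbb R$ and non-zero profiles $\phi_j$ that decay exponentially at $\pm\infty$. Their amplitudes tend to zero as $j\to\infty$. If $p<2$, so do their masses $\sum_n|\psi_n|^2$.*

*Proof.* The substitutions $n\mapsto-n$ and $\psi_n\mapsto(-1)^n\bar\psi_n$ preserve the form of the solution. They change the signs of $c$ and $F$, respectively. So assume $c>0$ and $F(0)>0$.

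Parametrize the unknown frequency by
$$\omega=c\kappa+2\cos\kappa\cosh\varepsilon,\qquad\text{where}\quad \sin\kappa=\frac{c\,\varepsilon}{2\sinh\varepsilon},\quad 0<\kappa<\frac\pi2 .$$
The substitution $\phi(x)=\varepsilon^{1/p}e^{i\kappa x}u(x)$ leads to (3.1) in the complex case, with $d=1$, $S=Q=1$ and
$$P(k)=2\cos\kappa\cosh\varepsilon-2\cos(\kappa+k)-ck,\qquad N(u)=|u|^{2p}F(\varepsilon^{2/p}|u|^2)u .$$
Conditions (A0) and (A1) are clear.

**Condition (A2).** Put $\kappa_o:=\arcsin(c/2)$ and $D(k):=ck+2\cos k$. Then $P_0(k)=D(\kappa_o)-D(\kappa_o+k)$. The critical points of $D$ are the maxima $\kappa_o+2\pi l$ and the minima $\pi-\kappa_o+2\pi l$, and $D(k+2\pi)=D(k)+2\pi c$.

Hence on $(-\infty,\kappa_o+2\pi]$ the equation $D=D(\kappa_o)$ has only the double root $\kappa_o$ and one simple root, which lies to the right of $\pi-\kappa_o$. There are no further real roots if $D(3\pi-\kappa_o)>D(\kappa_o)$. With $y=3\pi/2-\kappa_o$, this inequality reads $y>\tan y$, that is, $y<y_*$. Since $c=-2\cos y$, it is equivalent to $c>2c_*$. The bound at infinity follows from $|P(k)|\ge c|k|-C$ in a strip.

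**Condition (A3).** By construction $P(\pm i\varepsilon)=0$. So $P(k)=(k^2+\varepsilon^2)E(k)$ with $E$ entire and real on $\mathbb R$. At $\varepsilon=0$, one has $E(0)=\cos\kappa_o>0$. Take $v=E^{-1/2}$ near $0$. The simple root persists as a real root $\nu$ with $P'(\nu)<0$. Take $\chi=-1$ and $w=|P'(\nu)|^{-1/2}$.

**Condition (A4).** Equation (3.2) reads $\ddot a=a-F(0)v_o^{2p+2}a^{2p+1}$. A positive multiple of $\operatorname{sech}^{1/p}(p\tau)$ solves it.

Theorem 3.1 now applies. By (3.3), the amplitude is $O(\varepsilon^{1/p})$ and the mass is $O(\varepsilon^{2/p-1})$. $\square$

For $0<|c|\le2c_*$ there are further resonances, and Theorem 3.1 does not apply.

### 4.2. The diatomic FPUT chain

Consider
$$m_n\frac{d^2y_n}{dt^2}=\Phi'(y_{n+1}-y_n)-\Phi'(y_n-y_{n-1}). \tag{4.2}$$
The masses equal $m_1>0$ for odd $n$ and $m_2>0$ for even $n$. The potential $\Phi\in C^3(\mathbb R)$ satisfies $\Phi(0)=\Phi'(0)=0$, $\Phi''(0)=1$ and $\Phi'''(0)\ne0$. The speed of sound is $c_s=\sqrt{2/(m_1+m_2)}$. For equal masses, solitary waves are classical [13].

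**Theorem 4.2.** *Let $m_1\ne m_2$. There is a sequence of velocities $c\downarrow c_s$ for which (4.2) has a solution with*
$$y_{n+1}-y_n=r_1(n-ct)\ \ (n\text{ odd}),\qquad y_{n+1}-y_n=r_2(n-ct)\ \ (n\text{ even}),$$
*where $(r_1,r_2)$ is non-zero and decays exponentially at $\pm\infty$.*

*Proof.* It suffices to solve the equations for the differences $y_{n+1}-y_n$, since $y_0$ is then found from (4.2) by integration. Put
$$\mu:=\frac1{m_1}+\frac1{m_2},\qquad \beta(k):=\frac{e^{ik}}{m_2}+\frac{e^{-ik}}{m_1},\qquad \Lambda(k):=\begin{pmatrix}\mu&-\beta(k)\\-\beta(-k)&\mu\end{pmatrix}.$$
For $(r_1,r_2)=\varepsilon^2u$ we obtain (3.1) in the real case, with $P=c^2k^2-\Lambda$, $Q=\Lambda$ and
$$W(u)=\varepsilon^{-6}\sum_{j=1,2}\Big(\Phi(\varepsilon^2u_j)-\tfrac12\varepsilon^4u_j^2\Big).$$
The velocity $c=c(\varepsilon)$ is chosen below, with $c(0)=c_s$. Conditions (A0) and (A1) hold with $S$ exchanging the two coordinates.

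Put $q:=4m_1m_2/(m_1+m_2)^2\in(0,1)$. Then $c_s^2=\mu q/2$ and
$$\beta(k)=\mu\sqrt{1-q\sin^2k}\;e^{2i\vartheta(k)}$$
with $\vartheta$ odd and real-analytic. The eigenvalues and eigenvectors of $\Lambda$ are
$$\lambda_\pm=\mu\Big(1\pm\sqrt{1-q\sin^2k}\Big),\qquad e_-=\frac1{\sqrt2}\begin{pmatrix}e^{i\vartheta}\\ e^{-i\vartheta}\end{pmatrix},\qquad e_+=\frac i{\sqrt2}\begin{pmatrix}e^{i\vartheta}\\ -e^{-i\vartheta}\end{pmatrix}.$$
For real $k$ they satisfy $S\bar e_\pm=e_\pm$, and
$$M=\sum_\pm\frac{\lambda_\pm}{c^2k^2-\lambda_\pm}\,e_\pm e_\pm^* .$$

**Condition (A2).** We have
$$\det P_0=(c_s^2k^2-\lambda_-)(c_s^2k^2-\lambda_+)=\mu^2qk^4\Big(\frac q4-\frac{k^2-\sin^2k}{k^4}\Big). \tag{4.3}$$
By the Appendix, the last fraction decreases from $1/3$ to $0$ on $(0,\infty)$ and has negative derivative. So there is exactly one positive zero $\nu_o$, and it is simple. The bound at infinity holds because $\Lambda$ is bounded in a strip.

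**Condition (A3).** The factor $c_s^2k^2-\lambda_+$ is negative at $0$ and positive for large $k$. It is therefore the factor that vanishes at $\nu_o$, and its derivative there is positive. Thus $\chi=1$, and $w$ is a positive multiple of $e_+(\nu)$.

By (4.3) and $q/4<1/3$, the even function $\ell(k):=\lambda_-(k)/k^2$ equals $c_s^2-bk^2+O(k^4)$ with $b>0$. Choose
$$c^2:=\ell(i\varepsilon)=c_s^2+b\varepsilon^2+O(\varepsilon^4).$$
Near $0$ we then have $\ell/(c^2-\ell)=E(k)/(k^2+\varepsilon^2)$, with $E$ even, holomorphic and positive for real $k$. Take $v=\pm\sqrt E\,e_-$, with the sign of $\Phi'''(0)$.

**Condition (A4).** With this sign, (3.2) reads $\ddot a=a-b_1a^2$ with $b_1>0$. It is solved by $\frac3{2b_1}\operatorname{sech}^2(\tau/2)$.

The result follows from Theorem 3.1. $\square$

### 4.3. The discrete sine-Gordon equation

Consider
$$\frac{d^2y_n}{dt^2}=y_{n+1}-2y_n+y_{n-1}-h^2\sin y_n. \tag{4.4}$$

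**Theorem 4.3.** *For every $c\in(c_*,1)$ there is a sequence $h\downarrow0$ for which (4.4) has a solution $y_n=u(n-ct)$ with $u(-\infty)=2\pi$ and $u(+\infty)\in\{0,-2\pi\}$. Both limits are approached exponentially.*

*Proof.* Put $h^2:=4\sinh^2(\varepsilon/2)-c^2\varepsilon^2$. We obtain (3.1) in the real case, with $d=1$, $S=1$ and
$$P(k)=4\sin^2\frac k2-c^2k^2+h^2,\qquad Q=\frac{h^2}{\varepsilon^2},\qquad W(u)=\frac{u^2}2+\cos u-1 .$$
Since $c_*<c<1$, the function $P_0$ has exactly one positive zero, and $P_0'<0$ there. Also $P(\pm i\varepsilon)=0$. So (A0)–(A3) hold with
$$v=\sqrt{Q\,(k^2+\varepsilon^2)/P},\qquad w=\sqrt{Q/|P'(\nu)|},\qquad\chi=-1 .$$
In particular $v_+=v_-$ and $v_o=1$. Estimate (3.7) holds without a cut-off.

Equation (3.2) is $\ddot a=\sin a$, and we take $a=4\arctan e^{-\tau}$. Steps (a)–(c), the construction of $X^s$ and Proposition 3.2 do not use the evenness of $a$, so they remain valid. We only have to change the constraint and the definition of $X$.

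By (3.4),
$$1=\varepsilon^2M(0)=v_+^2+2\varepsilon^2w^2/\nu+\varepsilon^2\hat G(0). \tag{4.5}$$
Hence $X_*=(A_*,B_*,Z_*):=(\pi v_+,\pi v_+,2\pi\varepsilon w/\nu)$ solves (3.5)–(3.6) with $u=f=2\pi$. Since $N(2\pi-u)=2\pi-N(u)$, the function
$$X(\tau):=X_*-RX^s(-\tau)$$
solves the reduced system. It tends exponentially to $X_*$ as $\tau\to-\infty$. In this limit $J[f',f]\to0$ and $G*f\to2\pi\hat G(0)$. So (4.5) gives
$$H=2\pi^2\big(v_+^2+2\varepsilon^2w^2/\nu+\varepsilon^2\hat G(0)\big)-W(2\pi)=0 .$$

Since $a(0)=\pi$ and $\dot a(0)\ne0$, a unique small shift of $X^s$ achieves $A^s(0)+B^s(0)=\pi v_+$. Then (3.16) holds with
$$\sigma=Z_*-2\operatorname{Re}Z^s(0),$$
which is real, continuous, and tends to $0$ with $\varepsilon$.

If $\sigma$ vanishes for all small $\varepsilon$, then $X=X^s$ connects $u=2\pi$ to $u=0$. Otherwise Step (f) applies with $\sigma^2/|\sigma|^2=1$ and $g=\chi=-1$. Multiplication by $-1$ is a symmetry because $W$ is even. For a sequence $\varepsilon\to0$ we obtain $u(2L-x)=-u(x)$, so that $u$ connects $2\pi$ to $-2\pi$. $\square$

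## 5. Appendix

We show that $(k^2-\sin^2k)/k^4$ has negative derivative for $k>0$. The derivative equals $-j(2k)/(2k^5)$, where
$$j(y):=y^2+y\sin y+4\cos y-4 .$$
One has $j(0)=j'(0)=0$ and
$$j''(y)=4\sin\frac y2\,\Big(\sin\frac y2-\frac y2\cos\frac y2\Big)>0\qquad(0<y<2\pi).$$
So $j>0$ on $(0,2\pi]$. For $y\ge2\pi$, one has $j(y)\ge y^2-y-8>0$.
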